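\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\avol}{\widehat{\operatorname{vol}}}

\title[Dualizing sheaves and Frobenius]{Self-intersection of dualizing sheaves and Frobenius on the smooth fibers of arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a curve of genus $g\geq 2$ over a number field, we give an explicit lower bound for the self-intersection $\omega^2$ of the dualizing sheaf in terms of the numbers of points on its smooth fibers over finite fields. Modular curves attain the bound up to an absolute constant. It yields an inequality of Drinfeld--Vl\u{a}du\c{t} type that involves all primes at once. It also shows that $\omega^2$ controls the fourth moment of the normalized Frobenius traces, with no assumption of automorphy.
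\end{abstract}

\maketitle

Fix a number field $K$, with ring of integers $O_K$, and a smooth projective geometrically connected curve $C$ over $K$ of genus $g\geq 2$. Write $f:X\to\Spec(O_K)$ for its minimal regular model and $\omega_a^2$ for Zhang's admissible self-intersection of the dualizing sheaf \cite{Zh1}. This number is multiplied by $[K':K]$ under a finite extension $K'/K$. When $f$ is semistable, it is at most the Arakelov self-intersection $(\omega^{Ar}_{X/O_K}\cdot\omega^{Ar}_{X/O_K})$. Lower bounds for these numbers are the basis of the effective Bogomolov conjecture, and the main ones are these:
\begin{enumerate}
\item Singular fibers make a positive contribution to the Arakelov self-intersection (\cite{Zh1}, \cite{Bu}). Moriwaki showed that a reducible fiber over $P$ contributes at least $\log\#(O_K/P)/(6g-6)$. (\cite{Mo})
\item One always has $\omega_a^2>0$, and $\omega_a^2$ dominates the Faltings height up to a factor depending on $g$. (\cite{Ul}, \cite{Yu3})
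\item One has $\omega_a^2\geq\frac{g-1}{2g+1}\varphi(C)$, where $\varphi(C)$ is a sum of local terms at the singular and the infinite fibers. These terms have explicit lower bounds. (\cite{Zh3}, \cite{Ci}, \cite{dJ}, \cite{Wi2}, \cite{Wi3})
\end{enumerate}
None of these bounds involves the arithmetic of the smooth fibers. We show that a smooth fiber contributes as soon as it has unusually many or unusually few points.

Call a maximal ideal $P$ of $O_K$ \emph{good} if $X_P$ is smooth. Put $N(P)=\#(O_K/P)$ and $r_+=\max\{r,0\}$.

\begin{theorem}\label{main}
Let $P_1,\ldots,P_n$ be distinct good primes. For each $i$, choose any model $C_i$ of the geometric fiber $X_{\overline{P}_i}$ over a finite field $\FF_{q_i}$, and put $a_i=q_i+1-\#C_i(\FF_{q_i})$. Then, for every real number $t\geq 0$,
\[
\omega_a^2\ \geq\ \frac{2}{3g(g-1)(1+t^2)^2}\sum_{i=1}^n
\frac{\bigl(t|a_i|-q_i-gt^2-g+1\bigr)_+^3}{q_i^2}\,\log N(P_i).
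\]
\end{theorem}

\noindent
For example, $C_i$ may be $X_{P_i}$ itself, its extension to a larger finite field, or a twist. A superspecial fiber in characteristic $p$ has a model with $q_i=p^2$ and $|a_i|=2gp$ \cite{Ek}. Taking $t=p$, we see that such a fiber gives a positive contribution on its own, as a reducible fiber does.

The theorem is best possible up to an absolute constant. For the modular curves $X_0(\ell)$ of large prime level, the two sides can be brought within a factor $14$ of each other (Proposition~\ref{modular}). Thus the supersingular points in the smooth fibers already account for the order of magnitude $g\log g$ of $\omega_a^2$.

We give two consequences. The first concerns a sequence of curves of growing genus. Over one finite field $\FF_q$, the ratio of the number of points to the genus is asymptotically at most $\sqrt q-1$ \cite{DV}, and modular curves reach this limit for $q=p^2$ \cite{Ih}. If the curves come from a number field, the ratios at different primes satisfy a common constraint.

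\begin{corollary}\label{tower}
Let $C^{(j)}$ be curves over $K$ of genera $g_j\to\infty$. Let $S$ be a set of primes, each of which is good for $C^{(j)}$ when $j$ is large. For $P\in S$, fix a power $q_P$ of $N(P)$, and let $\beta_P$ be the lower limit of $\#X^{(j)}_P(\FF_{q_P})/g_j$. Then
\[
\sum_{P\in S}\frac{(\beta_P-2)_+^3}{q_P^2}\log N(P)\ \leq\ 6\liminf_{j\to\infty}\frac{\omega_a^2(C^{(j)})}{g_j}.
\]
\end{corollary}

\noindent
In particular, suppose that $K=\QQ$ and $\omega_a^2(C^{(j)})=O(g_j)$. Then the sequence can reach a fixed positive fraction of the Drinfeld--Vl\u{a}du\c{t} bound over $\FF_{p^2}$ only on a set of primes with $\sum(\log p)/p<\infty$.

The second consequence concerns one curve and all of its primes. For a good prime $P$, put
\[
\theta_P=\frac{N(P)+1-\#X_P(O_K/P)}{\sqrt{N(P)}},
\]
so that $|\theta_P|\leq 2g$ by Weil's theorem.

\begin{corollary}\label{moment}
With the sum taken over good primes,
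\[
\omega_a^2\ \geq\ \frac{1}{3g(g-1)}\ \limsup_{x\to\infty}\frac{1}{\log x}
\sum_{N(P)\leq x}\bigl(|\theta_P|-2\sqrt g\bigr)_+^4\,\frac{\log N(P)}{N(P)}.
\]
\end{corollary}

\noindent
This relates an Arakelov invariant to the distribution described by the Sato--Tate conjecture, although we assume nothing about the $L$-function of $C$. Weil's theorem bounds the upper limit by $16g^4$, so the corollary restricts the traces whenever $\omega_a^2$ is small compared with $g^2$. Lemma~\ref{equation} shows that this happens for curves of large genus with equations of moderate size. For $\omega_a^2$ much larger than $g^2$ it gives no information on the traces, and we do not know whether its dependence on $g$ is optimal.

As in \cite{Mo}, we improve an inequality of Hodge index type by inserting a vertical divisor. A smooth fiber of $X$ carries no useful vertical divisor, so we work on $X\times X$ and blow up the graph of Frobenius. The line bundle that we modify is one of Vojta's \cite{Vo}. It is nef in characteristic zero by Hurwitz's formula, but it can have negative degree on that graph. Intersecting with the graph of Frobenius goes back to Weil, and making auxiliary sections vanish along it is reminiscent of the method of Stepanov and Bombieri.

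\bigskip
We use integrable adelic $\QQ$-line bundles \cite{Zh2}, \cite{YZ}, written additively. A symbol with a bar denotes a metrized bundle, and the same symbol without the bar denotes the underlying bundle. Arithmetic intersection numbers are not divided by $[K:\QQ]$. For a real number $c$, the bundle $\bar L(c)$ is obtained by multiplying every archimedean metric of $\bar L$ by $e^{-c/[K:\QQ]}$. On a surface over $K$, we then have
\[
\bar L(c)\cdot\bar M\cdot\bar N=\bar L\cdot\bar M\cdot\bar N+c\,(M\cdot N).
\]
A bundle is \emph{semipositive} if its metrics are uniform limits of metrics coming from relatively nef models with semipositive curvature. It is \emph{nef} if these models can also be taken of non-negative degree on horizontal curves. It is \emph{effective} if a positive multiple has a non-zero section of supremum norm at most $1$ at every place.

Let $Y=C\times C$, with projections $p_1,p_2$ and diagonal $\Delta$. Let $\bar\omega$ and $\bar\Delta$ be $\omega_{C/K}$ and $\OO_Y(\Delta)$ with their admissible metrics. These are defined over $K$ even if $f$ is not semistable \cite[Appendix]{Yu3}. We set
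\[
\bar\xi_i=\frac{p_i^*\bar\omega}{2g-2},\qquad
w=\frac{\omega_a^2}{(2g-2)^2},\qquad
\bar B=(\bar\Delta-\bar\xi_1-\bar\xi_2)(w).
\]
On $Y$ we have $\xi_i^2=0$, $\xi_1\cdot\xi_2=1$, $B\cdot\xi_i=0$ and $B^2=-2g$. We need the following standard properties of admissible metrics (\cite{Zh1}, \cite{Zh3}, \cite{dJ}, \cite[\S 2]{Yu3}).
\begin{enumerate}
\item[(A.1)] The bundle $\bar\omega$ is nef; in particular $w\geq0$. At a good prime, the metrics of $\bar\omega$ and $\bar\Delta$ are those defined by $\omega_{X/O_K}$ and by the diagonal of $X\times_{O_K}X$.
\item[(A.2)] For $i,j\in\{1,2\}$,
\[
\bar\xi_i^3=0,\qquad \bar\xi_1^2\cdot\bar\xi_2=\bar\xi_1\cdot\bar\xi_2^2=\bar\Delta\cdot\bar\xi_i\cdot\bar\xi_j=w,\qquad
\bar\Delta^2\cdot\bar\xi_i=-(2g-2)w.
\]
\item[(A.3)] For all integers $l,m$, the bundle $gl^2\bar\xi_1+gm^2\bar\xi_2-lm\bar B$ is semipositive.
\end{enumerate}
Here (A.2) follows from adjunction and the projection formula. For (A.3), consider the morphism
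\[
Y\to\operatorname{Jac}(C),\qquad (x,y)\mapsto(2g-2)(lx+my)-(l+m)\omega .
\]
The pull-back of the canonically metrized symmetric theta class is $(2g-2)^2$ times the bundle in (A.3), up to a constant twist.

We put $\nu=\bar B^3$. This number equals $\frac{2g+1}{2g-2}\omega_a^2-\varphi(C)$, the height of the canonical Gross--Schoen cycle \cite{Zh3}. Its value is not needed, because it cancels in the proof of Theorem~\ref{main}.

For a rational number $t$ of either sign, we define
\[
\alpha=gt^2+g-1,\qquad \bar D=\alpha\bar\xi_1+\bar\xi_2+t\bar B .
\]
The first lemma is due to Vojta \cite{Vo}; see \cite{Ra} for both signs of $t$. We include the proof, since it is where characteristic zero is used.

\begin{lemma}\label{vojta}
The bundle $D$ is nef, $D\cdot\xi_1=1$ and $D^2=2g-2$.
\end{lemma}

\begin{proof}
The two numbers are immediate. Let $Z$ be an irreducible curve on $Y_{\overline K}$, and put $d_i=Z\cdot\xi_i$. If $d_1d_2=0$, then $Z$ is a fiber of a projection and $D\cdot Z>0$. Assume that $d_1d_2>0$.

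The normalization of $Z$ is a separable cover of the second factor, of degree $d_2$. The formulas of adjunction and of Hurwitz give
\[
Z^2+(2g-2)(d_1+d_2)\geq(2g-2)d_2 .
\]
Write $Z\equiv d_2\xi_1+d_1\xi_2+Z_0$, so that $Z_0$ is orthogonal to $\xi_1$ and $\xi_2$. With $e=d_2+(g-1)d_1$, the last inequality becomes $-Z_0^2\leq 2d_1e$. By the Hodge index theorem,
\[
(B\cdot Z_0)^2\leq B^2\,Z_0^2\leq 4gd_1e .
\]
It follows that
\[
D\cdot Z=gt^2d_1+e+t\,(B\cdot Z_0)\geq\bigl(|t|\sqrt{gd_1}-\sqrt e\bigr)^2\geq0. \qedhere
\]
\end{proof}

\begin{lemma}\label{numbers}
We have
\[
3D^2\,(\bar D\cdot\bar\xi_1\cdot\bar\xi_2)-\bar D^3=\frac{3g}{4(g-1)}(1+t^2)^2\omega_a^2-t^3\nu .
\]
\end{lemma}

\begin{proof}
By (A.2),
\[
\bar B\cdot\bar\xi_i^2=w-w=0,\qquad \bar B\cdot\bar\xi_1\cdot\bar\xi_2=w-2w+w=0 .
\]
Since also $B\cdot\xi_i=0$, we get
\[
\bar B^2\cdot\bar\xi_i=\bar B\cdot\bar\Delta\cdot\bar\xi_i=-(2g-2)w-2w+w=-(2g-1)w .
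\]
Therefore $\bar D\cdot\bar\xi_1\cdot\bar\xi_2=(\alpha+1)w$ and
\[
\bar D^3=3\alpha(\alpha+1)w-3(2g-1)t^2(\alpha+1)w+t^3\nu .
\]
The left side in the statement is thus
\[
3(\alpha+1)\bigl(2g-2-\alpha+(2g-1)t^2\bigr)w-t^3\nu .
\]
Here $\alpha+1=g(1+t^2)$, and the next factor equals $(g-1)(1+t^2)$.
\end{proof}

We now construct the vertical divisors. Let $P$ be a good prime. Let $\phi:X_P\to X_P$ be a morphism over $O_K/P$ of degree $q\geq1$, and let $\Gamma=\{(x,\phi(x))\}$ be its graph. Define $a$ and $\delta$ by
\[
\Gamma\cdot\Delta=q+1-a\quad\text{on }X_P\times X_P,\qquad \delta=ta-q-\alpha .
\]

\begin{lemma}\label{blowup}
There is an adelic line bundle $\bar E$ on $Y$, with trivial underlying bundle and trivial metrics away from $P$, such that:
\begin{enumerate}
\item[\ref{blowup}.1.] $\bar E\cdot\bar D^2=\bar E\cdot\bar\xi_1\cdot\bar\xi_2=0$.
\item[\ref{blowup}.2.] $\bar E^2\cdot\bar D=\delta\log N(P)$ and $\bar E^3=(2g-2)q\log N(P)$.
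\item[\ref{blowup}.3.] If $0<\sigma<b$ are rational, then $T\bar\xi_1+b\bar\xi_2-\sigma\bar E$ is semipositive for all large rational $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the restriction of $X$ to the local ring of $O_K$ at $P$. We regard $\Gamma$ as a smooth curve in the closed fiber of the regular three-dimensional scheme $\mathcal X\times\mathcal X$. Let $\mathcal Y\to\mathcal X\times\mathcal X$ be the blowing-up along $\Gamma$, with exceptional divisor $\mathcal E$. We define the metric of $\bar E$ at $P$ by $\OO_{\mathcal Y}(\mathcal E)$.

By (A.1), the metrics of $\bar\xi_1$, $\bar\xi_2$ and $\bar D$ at $P$ come from $\QQ$-line bundles on $\mathcal X\times\mathcal X$, which we denote by $\xi_1,\xi_2,D$. Each arithmetic intersection number in the statement is therefore $\log N(P)$ times an intersection number on $\mathcal Y$, computed over $O_K/P$.

Let $\mathcal N$ be the normal bundle of $\Gamma$ in $\mathcal X\times\mathcal X$. For bundles $M,M'$ pulled back from $\mathcal X\times\mathcal X$, the usual formulas for blowing up a curve are
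\[
\mathcal E\cdot M\cdot M'=0,\qquad \mathcal E^2\cdot M=-\deg(M|_\Gamma),\qquad \mathcal E^3=-\deg\mathcal N .
\]
The first gives \ref{blowup}.1. The degrees of $\xi_1$, $\xi_2$ and $B$ on $\Gamma$ are $1$, $q$ and $-a$, so $\deg(D|_\Gamma)=-\delta$. The normal bundle of $\Gamma$ in the closed fiber is $\phi^*T_{X_P}$, and the closed fiber has trivial normal bundle. Hence $\deg\mathcal N=-(2g-2)q$, which proves \ref{blowup}.2.

For \ref{blowup}.3, only the metric at $P$ is in question. Consider the morphism $\rho:\mathcal Y\to\mathcal X$ induced by the first projection. The curve $\Gamma$ is a section over $X_P$. It is thus given locally by $\varpi=z=0$, where $\varpi$ is a uniformizer at $P$ and $z$ is a coordinate along the fibers of the first projection. The blowing-up is given locally by $\varpi U=zV$, with homogeneous coordinates $U,V$.

So the fiber of $\rho$ over a geometric point of $X_P$ is the union of a copy of $X_{\overline P}$ and a projective line. The degrees of $\mathcal E$ on these components are $1$ and $-1$. The degrees of $b\xi_2-\sigma\mathcal E$ are then $b-\sigma>0$ and $\sigma>0$. On all other fibers its degree is $b$. Hence $b\xi_2-\sigma\mathcal E$ is $\rho$-ample. Since the dualizing sheaf of $\mathcal X$ is ample, $T\xi_1+b\xi_2-\sigma\mathcal E$ is ample on $\mathcal Y$ for large $T$.
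\end{proof}

The next lemma replaces the Hodge index theorem. It is a variant of a recent inequality of Zhang \cite[Theorem~A]{Zh4}, who uses analytic torsion. We give a different proof, based on the following facts about the arithmetic volume on a projective surface over $K$ (\cite{Zh2}, \cite{Yu1}, \cite{Yu2}, \cite{Ch}; see \cite[Chapter~5]{YZ} for the adelic form).
\begin{enumerate}
\item[(V.1)] If $\bar L$ is semipositive and $L$ is ample, then $\bar L(c)$ is nef for large $c$. If $\bar F$ is effective and $\bar M,\bar N$ are nef, then $\bar F\cdot\bar M\cdot\bar N\geq0$.
\item[(V.2)] The volume $\avol$ is a birational invariant, and adding an effective bundle does not decrease it. A bundle of positive volume is effective.
\item[(V.3)] (Yuan's inequality.) If $\bar M,\bar N$ are nef, then $\avol(\bar M-\bar N)\geq\bar M^3-3\bar M^2\cdot\bar N$.
\item[(V.4)] (Fujita approximation.) Write $\bar M\preceq\bar L$ if $\bar M$ is a nef bundle on a projective birational model $\pi:Y'\to Y$ and $\pi^*\bar L-\bar M$ is effective. If $\avol(\bar L)>0$, then $\avol(\bar L)=\sup_{\bar M\preceq\bar L}\bar M^3$.
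\end{enumerate}
We omit $\pi^*$ from now on.

\begin{lemma}\label{index}
Let $\bar L$ be an adelic $\QQ$-line bundle on $Y$ with $L$ nef and $L^2>0$. Suppose that, for some rational $T>0$, the bundle $\bar L+T\bar\xi_1$ is semipositive and $L+T\xi_1$ is ample. Then
\[
\bar L^3\leq 3L^2\,(\bar L\cdot\bar\xi_1\cdot\bar\xi_2).
\]
\end{lemma}

\begin{proof}
We begin with an estimate for the loss of volume when a nef bundle is subtracted.

\begin{claim}\label{step}
Let $\bar G$ and $\bar N$ be bundles on $Y$ with $\bar N$ nef. Let $r\geq0$ satisfy $\bar M^2\cdot\bar N\leq r$ for all $\bar M\preceq\bar G$. Then $\avol(\bar G-\bar N)\geq\avol(\bar G)-3r$.
\end{claim}

This is clear if $\avol(\bar G)=0$. Otherwise, (V.2) and (V.3) give $\avol(\bar G-\bar N)\geq\bar M^3-3r$ for every $\bar M\preceq\bar G$, and (V.4) proves the claim.

\medskip
Our aim is to show that
\begin{equation}\label{vol}
\avol(\bar L)\geq\bar L^3 .
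\end{equation}
Choose $c_0\geq0$ such that $\bar H=\bar L(c_0)+T\bar\xi_1$ is nef. Take $c\geq c_0+Tw$, and put $\bar L_s=\bar L(c)+s\bar\xi_1$ for rational $s\in[0,T]$. We have $L\cdot\xi_1=(L+T\xi_1)\cdot\xi_1>0$. After increasing $c$, we may therefore assume that $\bar L_s^2\cdot\bar\xi_1\geq0$ for all these $s$.

Let $\bar M\preceq\bar L_s$, and put $\bar F=\bar L_s-\bar M$. The projection formula gives $\bar F\cdot\bar\xi_1^2=w\,(F\cdot\xi_1)$. Hence
\begin{align*}
\bar L_s^2\cdot\bar\xi_1-\bar M^2\cdot\bar\xi_1
&=\bar F\cdot\bar M\cdot\bar\xi_1+\bar F\cdot\bar L_s\cdot\bar\xi_1\\
&=\bar F\cdot(\bar M+\bar H)\cdot\bar\xi_1+\bigl(c-c_0-(T-s)w\bigr)(F\cdot\xi_1).
\end{align*}
Both terms are non-negative, by (V.1) and the choice of $c$. So Claim~\ref{step} gives, for rational $0<\eta\leq s$,
\[
\avol(\bar L_{s-\eta})\geq\avol(\bar L_s)-3\eta\,\bar L_s^2\cdot\bar\xi_1 .
\]
Since $\bar L_T$ is nef, $\avol(\bar L_T)\geq\bar L_T^3$. We sum over a partition of $[0,T]$ and let its mesh tend to zero. As $3\bar L_s^2\cdot\bar\xi_1$ is the derivative of the polynomial $\bar L_s^3$, the result is
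\[
\avol(\bar L(c))\geq\bar L_T^3-3\int_0^T\bar L_s^2\cdot\bar\xi_1\,ds=\bar L_0^3=\bar L^3+3cL^2 .
\]
If $\bar M\preceq\bar L(c)$, then $L^2-M^2=(L-M)\cdot(L+M)\geq0$, because $L$ is nef. We may thus apply Claim~\ref{step} with $\bar G=\bar L(c)$, $\bar N=\bar\OO(c)$ and $r=cL^2$. This proves \eqref{vol}.

Finally, let $\kappa$ be a real number with $3\kappa L^2<\bar L^3$. The bundle $\bar L(-\kappa)$ also satisfies our hypotheses. By \eqref{vol} it has positive volume, so it is effective. Then (V.1) gives
\[
0\leq\bar L(-\kappa)\cdot\bar\xi_1\cdot\bar\xi_2=\bar L\cdot\bar\xi_1\cdot\bar\xi_2-\kappa .
\]
Letting $\kappa$ tend to $\bar L^3/(3L^2)$ finishes the proof.
\end{proof}

\bigskip
We can now prove Theorem~\ref{main}. It follows from a more precise statement that keeps track of the signs of the $a_i$. Indeed, if we add the inequalities below for $t$ and $-t$, the terms containing $\nu$ cancel and Theorem~\ref{main} results.

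\begin{theorem}\label{signed}
With the notation of Theorem~\ref{main}, for every real number $t$,
\[
\sum_{i=1}^n\frac{(ta_i-q_i-gt^2-g+1)_+^3}{q_i^2}\log N(P_i)
\leq\frac34\,g(g-1)(1+t^2)^2\omega_a^2-(g-1)^2t^3\nu .
\]
\end{theorem}

\begin{proof}
By continuity, we may take $t$ rational and non-zero. Put $\delta_i=ta_i-q_i-\alpha$. We discard the indices with $\delta_i\leq0$, allowing $n=0$.

The Frobenius endomorphism of $C_i$ over $\FF_{q_i}$ induces an endomorphism $\phi_i$ of $X_{\overline P_i}$ of degree $q_i$. Its graph has intersection number $q_i+1-a_i$ with the diagonal. Choose $m$ such that each $\phi_i$ is defined over the extension of $O_K/P_i$ of degree $m$. By \cite[Lemma~5]{Mo}, there is an extension of $K$ of degree $m$ in which every $P_i$ is inert. Passing to it multiplies $\omega_a^2$, $\nu$ and each $\log N(P_i)$ by $m$, and leaves $q_i$ and $a_i$ unchanged. We may therefore assume that $\phi_i$ is defined over $O_K/P_i$.

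Let $\bar E_i$ be the bundle attached to $\phi_i$ by Lemma~\ref{blowup}. We set
\[
\sigma_i=\frac{\delta_i}{(g-1)q_i},\qquad \bar L=\bar D-\sum_{i=1}^n\sigma_i\bar E_i ,
\]
and check that $\bar L$ satisfies the hypotheses of Lemma~\ref{index}.

Its underlying bundle is $D$, which is nef with $D^2>0$ by Lemma~\ref{vojta}. For $T>0$, the class $D+T\xi_1$ has positive square and positive degree on every curve. It is therefore ample.

Weil's bound $a_i^2\leq4g^2q_i$ gives $ta_i-gt^2\leq a_i^2/(4g)\leq gq_i$. Hence $\delta_i\leq(g-1)(q_i-1)$, and so $0<\sigma_i<1$. Choose a rational number $b\in(0,1)$ larger than every $\sigma_i$. By (A.3), the bundle
\[
\frac{g^2t^2}{1-b}\,\bar\xi_1+(1-b)\bar\xi_2+t\bar B
\]
is semipositive. By \ref{blowup}.3, applied at each of the distinct primes $P_i$, the bundle
\[
T'\bar\xi_1+b\bar\xi_2-\sum_{i=1}^n\sigma_i\bar E_i
\]
is semipositive for large $T'$. Adding the two, we see that $\bar L+T\bar\xi_1$ is semipositive for large $T$.

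Lemma~\ref{index} and \ref{blowup}.1 now give
\[
\bar L^3\leq3D^2\,(\bar D\cdot\bar\xi_1\cdot\bar\xi_2).
\]
An intersection number containing both $\bar E_i$ and $\bar E_j$ with $i\neq j$ is zero. Thus \ref{blowup}.1 and \ref{blowup}.2 give
\begin{align*}
\bar L^3&=\bar D^3+\sum_{i=1}^n\bigl(3\sigma_i^2\delta_i-(2g-2)q_i\sigma_i^3\bigr)\log N(P_i)\\
&=\bar D^3+\frac1{(g-1)^2}\sum_{i=1}^n\frac{\delta_i^3}{q_i^2}\log N(P_i).
\end{align*}
The theorem follows from Lemma~\ref{numbers}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tower}]
We have $|a_i|\geq\#C_i(\FF_{q_i})-q_i-1$. With $t=1$, Theorem~\ref{main} therefore gives
\[
\frac{6\,\omega_a^2}{g}\geq\sum_{i=1}^n\left(\frac{\#C_i(\FF_{q_i})}{g}-2-\frac{2q_i}{g}\right)_+^3\frac{\log N(P_i)}{q_i^2}.
\]
Apply this to $C^{(j)}$ and a fixed finite subset of $S$, and let $j\to\infty$. Then take the supremum over the finite subsets.
\end{proof}

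\begin{proof}[Proof of Corollary~\ref{moment}]
For a good prime $P$, write $q=N(P)$, $s=|\theta_P|/\sqrt g$ and
\[
\delta_P(t)=t|\theta_P|\sqrt q-q-gt^2-g+1 .
\]
By Theorem~\ref{main},
\[
\sum_{4g^2\leq N(P)\leq x}\delta_P(t)_+^3\,\frac{\log q}{q^2}\leq\frac32\,g(g-1)(1+t^2)^2\omega_a^2 .
\]
We multiply by $t^{-5}$ and integrate over $1\leq t\leq2\sqrt x$. In the rest of this proof, implied constants may depend on $C$ and $K$. The right side becomes
\[
\frac34\,g(g-1)\,\omega_a^2\log x+O(1).
\]

Since $|\theta_P|\leq2g$, the function $\delta_P(t)$ can be positive only for $\sqrt q/(2g)<t<2\sqrt q$. For the primes in the sum, this interval lies inside the range of integration. The substitution $t=\sqrt{q/g}\,/u$ gives
\begin{align*}
\int_0^\infty\delta_P(t)_+^3\,\frac{dt}{t^5}
&=g^2q\int_0^\infty\Bigl(s-\Bigl(1+\frac{g-1}{q}\Bigr)u-\frac1u\Bigr)_+^3du\\
&\geq g^2q\int_1^\infty(s-u-1)_+^3\,du-O(1)\\
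&=\frac q4\bigl(|\theta_P|-2\sqrt g\bigr)_+^4-O(1).
\end{align*}
The error is uniform in $P$ because $s\leq2\sqrt g$. Since $\sum_P(\log q)/q^2$ converges, we obtain
\[
\sum_{N(P)\leq x}\bigl(|\theta_P|-2\sqrt g\bigr)_+^4\,\frac{\log q}{q}\leq3g(g-1)\,\omega_a^2\log x+O(1). \qedhere
\]
\end{proof}

\bigskip
It remains to compare our bound with the true size of $\omega_a^2$. We first show that Theorem~\ref{main} is sharp up to an absolute constant.

\begin{proposition}\label{modular}
Let $C=X_0(\ell)$ over $\QQ$, where $\ell$ is a prime tending to infinity. In Theorem~\ref{main}, take $t=\sqrt3$, take all primes $p\leq g$, and consider the fiber at $p$ over $\FF_{p^2}$. Then the right side is at least $(\sqrt3/8+o(1))\,g\log g$, while the left side is at most $(3+o(1))\,g\log g$.
\end{proposition}

\begin{proof}
We have $g\leq(\ell+1)/12$ and $g\sim\ell/12$. The curve is semistable, and all primes $p\leq g$ are good. Michel and Ullmo \cite{MU} proved that $(\omega^{Ar}_{X/\ZZ}\cdot\omega^{Ar}_{X/\ZZ})\sim3g\log\ell$. This gives the assertion on the left side.

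The supersingular points of the fiber at $p$ are rational over $\FF_{p^2}$. By the mass formula, there are at least $(p-1)(\ell+1)/12\geq(p-1)g$ of them (cf.\ \cite{Og}, \cite{Ih}). So there is an absolute constant $c$ such that
\[
t|a_i|-q_i-gt^2-g+1\geq\sqrt3\,gp\Bigl(1-\frac cp-\frac{cp}g\Bigr).
\]
We use $(1-r)_+^3\geq1-3r$ for $r\geq 0$, together with the estimates of Mertens and Chebyshev. The right side is then at least
\[
\frac{\sqrt3}{8}\,g\sum_{p\leq g}\Bigl(1-\frac{3c}p-\frac{3cp}g\Bigr)\frac{\log p}p
=\frac{\sqrt3}{8}\,g\bigl(\log g+O(1)\bigr). \qedhere
\]
\end{proof}

The last lemma, proved by standard methods, shows that the same order $g\log g$ is an upper bound for any curve whose equation has degree and coefficients bounded by a power of $g$.

\begin{lemma}\label{equation}
Let $K=\QQ$, and let $C$ be birational to the curve $F(x,y)=0$. Assume that $F\in\ZZ[x,y]$ is absolutely irreducible, has degree at most $d$ in each variable, and has coefficients of absolute value at most $H$. Then
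\[
\omega_a^2\leq 54\,g\log(d+1)+12\,g\log H .
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is primitive. Let $(m,n)$ be its bidegree, so that $2\leq m,n\leq d$. Take a number field $K'$ over which $C$ has a regular semistable model $X'$, and put $\Lambda=H^0(X',\omega_{X'/O_{K'}})$. Give $\Lambda$ the norms $\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta$, and put $h=\widehat{\deg}\,\Lambda/[K':\QQ]$.

The Noether formula (\cite{Fa}, \cite{MB}) gives
\[
12h\geq\omega_a^2+\delta_{\mathrm{Fal}}(C)-4g\log2\pi .
\]
Wilms \cite{Wi1} proved that $\delta_{\mathrm{Fal}}(C)>-2g\log(2\pi^4)$. Hence
\begin{equation}\label{noether}
\omega_a^2\leq12h+6g\log(2\pi^2).
\end{equation}

Let $\mathcal Z\subset\PP^1\times\PP^1$ be the hypersurface over $O_{K'}$ defined by $F$. The global sections of its dualizing sheaf are the forms $A\,dx/F_y$, where $A\in O_{K'}[x,y]$ has bidegree at most $(m-2,n-2)$. After blowing up closed points of $X'$, which does not change $\Lambda$, we get a proper birational morphism to $\mathcal Z$. Its trace map shows that every $\eta\in\Lambda$ is such a form.

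Fix a complex embedding of $K'$. For all but finitely many $x$, the polynomial $F(x,\cdot)$ has $n$ distinct roots $y_j$. Lagrange interpolation gives
\[
A(x,y)=\sum_{j=1}^n\frac{A(x,y_j)}{F_y(x,y_j)}\cdot\frac{F(x,y)}{y-y_j}.
\]
Write $F=\sum f_i(x)y^i$. The coefficient of $y^k$ in $F/(y-y_j)$ is $\sum_{i>k}f_iy_j^{i-k-1}$. For $y_j\neq0$, it also equals $-\sum_{i\leq k}f_iy_j^{i-k-1}$. We use the first expression if $|y_j|\leq1$ and the second otherwise. For $|x|\leq1$, the coefficient is then at most $(d+1)^2H$ in absolute value.

Write $A=\sum A_k(x)y^k$. For $|x|\leq1$, the Cauchy--Schwarz inequality gives
\[
\sum_k|A_k(x)|^2\leq d^2(d+1)^4H^2\sum_{j=1}^n\left|\frac{A(x,y_j)}{F_y(x,y_j)}\right|^2 .
\]
Let $|A|$ be the euclidean norm of the coefficients of $A$. Integrating over the unit disc, on which the monomials are orthogonal, we find
\[
|A|^2\leq\pi^{-1}(d+1)^7H^2\,\|\eta\|^2 .
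\]
With the norms $|A|$, the module $\Lambda$ is a submodule of a trivial hermitian bundle, so its degree is at most $0$. Therefore $h\leq\frac g2\log\bigl(\pi^{-1}(d+1)^7H^2\bigr)$. The lemma follows from \eqref{noether} and $2\pi\leq(d+1)^2$.
\end{proof}

\end{document}
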